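\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}{Fact}
\newtheorem*{theoremb}{Theorem 1.b}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Universal limit theorems for smooth deterministic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a mixing, volume preserving, real-analytic diffeomorphism of zero topological entropy for which every probability law, and every self-similar process with stationary increments of index $H\in(0,1]$, is the limit of the normalised ergodic sums of a $C^\infty$ function. By Lamperti's theorem these are all the scaling limits available to bounded functions. Ergodic $C^\infty$ examples exist on every closed connected manifold of dimension at least five.
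\end{abstract}

\maketitle

\section{Introduction}

An $\R^d$-valued process $Y=(Y(t))_{t\geq0}$ is \textbf{self-similar} of index $H>0$ if for every $c>0$ the processes $Y(c\,\cdot)$ and $c^HY$ have the same finite dimensional distributions. It has \textbf{stationary increments} if the same is true of $Y(s+\cdot)-Y(s)$ and $Y-Y(0)$ for every $s>0$. A process with both properties is called \textbf{$H$-sssi}. Examples are Brownian motion, fractional Brownian motions, Hermite processes, strictly $\alpha$-stable L\'evy motions ($H=1/\alpha$), and $Y(t)=tY(1)$ with $Y(1)$ arbitrary ($H=1$).

Let $T$ be a probability preserving transformation, $f$ a measurable function and $S_n(f)=\sum_{k=0}^{n-1}f\circ T^k$. Adapting a term from \cite{KVfunc}, we say that $f$ \textbf{simulates} $Y$ with normalisation $b(n)\to\infty$ if the finite dimensional distributions of
\[
W_n(t)=\frac{S_{[nt]}(f)}{b(n)}
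\]
converge to those of $Y$. Lamperti proved that if such a $Y$ is real valued, continuous in probability and non-degenerate at all positive times, then it is $H$-sssi for some $H>0$ and $b$ is regularly varying of index $H$; see \cite{Lam} and \cite[Section 8.5]{BGT}. When $f$ is bounded, this forces $H\leq1$.

Zero entropy is no obstacle to limit theorems for measurable functions. Burton and Denker \cite{BD} found in every aperiodic system a function which satisfies the CLT. Lacey \cite{Lac} simulated a class of self-similar processes with a spectral representation, and Voln\'y \cite{Vol} obtained the weak invariance principle. Thouvenot and Weiss \cite{TW} showed that every probability law on $\R$ is a limit law, see also \cite{AW}. Kosloff and Voln\'y obtained the local limit theorem \cite{KVllt}, the symmetric stable laws with the scaling $n^{1/\alpha}$ \cite{KV}, a large class of stable L\'evy motions \cite{KVfunc}, and strong invariance principles \cite{KVstrong}. In \cite{KVfunc} they ask which processes can be simulated.

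Much less is known when the system and the function are required to be smooth. Non-Gaussian limits do occur in particular families: stable ones for non-uniformly hyperbolic maps \cite{Gou,MZ}, and the limits found by Bufetov and Forni \cite{BF} for horocycle flows. At zero entropy even the Gaussian case is recent. Dolgopyat, Dong, Kanigowski and N\'andori \cite{DDKN} constructed $C^r$ diffeomorphisms with the classical CLT, in a dimension which grows with $r$. Dolgopyat, Fayad and Kanigowski \cite{DFK} constructed analytic flows of zero metric entropy with this property, and Colbrook and Stepaniants \cite{CS} an analytic diffeomorphism of zero topological entropy. In these three examples the CLT holds for all smooth observables.

Here we determine which processes can be simulated by smooth functions on smooth systems. Smoothness and zero entropy turn out to add no restriction to those of Lamperti, and a single diffeomorphism produces all the limits.

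Call $b$ \textbf{admissible of index $H$} if it is a positive regularly varying function of index $H\in(0,1]$ and
\begin{equation}\label{eq:adm}
\lim_{x\to\infty}\frac{b(x)(\log x)^K}{x}=0\quad\text{for every }K>0.
\end{equation}
This condition is automatic for $H<1$. An example with $H=1$ is $b(x)=xe^{-\sqrt{\ln x}}$. A diffeomorphism $T$ of a closed manifold $M$ which preserves a smooth probability measure $m$ is \textbf{universal} if for every $H\in(0,1]$, every $\R^d$-valued $H$-sssi process $Y$ and every admissible $b$ of index $H$, there is $f\in C^\infty(M,\R^d)$ such that, under $m$:
\begin{itemize}
\item $f$ simulates $Y$ with normalisation $b$;
\item if $Y$ has c\`adl\`ag paths, then $W_n$ converges in distribution to $Y$ in the Skorohod space $\D[0,1]$ with the $M_1$ topology.
\end{itemize}
When $Y$ has continuous paths, the second item gives convergence in the $J_1$ topology, which is the usual weak invariance principle.

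\begin{theorem}\label{thm:main}
There are a closed real-analytic manifold $M$ of dimension five, an analytic volume $m$ of mass one, and a real-analytic diffeomorphism $T$ of $M$ which preserves $m$, is mixing, has zero topological entropy and is universal.
\end{theorem}

\begin{theorem}\label{thm:any}
Let $M'$ be a closed connected manifold of dimension at least five and $m'$ a probability measure on it with a smooth positive density. There is a $C^\infty$ diffeomorphism of $M'$ which preserves $m'$, is ergodic, has zero topological entropy and is universal.
\end{theorem}

Together with Lamperti's theorem, this gives a classification. Let $T$ be any of these diffeomorphisms.

\begin{corollary}\label{cor:class}
Let $Y$ be a real valued process which is continuous in probability and non-degenerate at all positive times. The following are equivalent.
\begin{itemize}
\item[(a)] $Y$ is simulated by a bounded measurable function in some probability preserving system.
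\item[(b)] $Y$ is $H$-sssi for some $H\in(0,1]$.
\item[(c)] $Y$ is simulated by a $C^\infty$ function over $T$.
\end{itemize}
\end{corollary}

Taking for $Y$ a linear process or a L\'evy motion gives smooth counterparts of the theorems of Thouvenot--Weiss and Kosloff--Voln\'y.

\begin{corollary}\label{cor:laws} $ $
\begin{itemize}
\item[(a)] For every probability law on $\R^d$ there is a $C^\infty$ function $f$ such that $S_n(f)/(ne^{-\sqrt{\ln n}})$ converges in distribution to this law.
\item[(b)] For every $\alpha\in(1,2]$ and every strictly $\alpha$-stable L\'evy motion $Y$, symmetric or not, there is a $C^\infty$ function $f$ such that $n^{-1/\alpha}S_{[nt]}(f)$ converges in distribution to $Y$ in the $M_1$ topology.
\end{itemize}
\end{corollary}

All limits are along the full sequence of integers. As far as we know, Corollaries \ref{cor:class} and \ref{cor:laws}.(a) are new even if positive entropy is allowed. For $\alpha<2$ one cannot replace $M_1$ by $J_1$, because the jumps of $W_n$ tend to zero. For $\alpha\leq1$ the ergodic theorem rules out bounded functions at the scale $n^{1/\alpha}$. In that range our construction still gives the stable CLT, with a function which is $C^\infty$ off a submanifold of codimension two. We do not know whether $f$ can be chosen real-analytic, or whether the dimension can be lowered.

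\subsection{Organisation of the paper}
Section \ref{sec:system} describes the system of Theorem \ref{thm:main}. It is an extension of a Kochergin flow with a homogeneous fibre, as in \cite{DFK}, and the fibre is moved by both the geodesic and the horocycle flow, as in \cite{CS}. The new feature is that the geodesic displacement is a coboundary with an unbounded transfer function $u$. Consider a function on the fibre which changes on the time scale $2^a$ and has derivatives exponentially large in $a$. Over the region where $u$ is close to $a$, the geodesic displacement removes these large derivatives. Orbits sample this region in a time which is only polynomial in $a$. We can therefore move the function into the region by adding a small coboundary, and this makes its $C^r$ norms polynomial in $a$ for every $r$ (Lemma \ref{lem:smooth}).

In Section \ref{sec:function} we copy finite pieces of $Y$ into towers and add the resulting coboundaries. In Section \ref{sec:proof} we prove convergence by separating small, middle and large scales. This general plan is that of \cite{BD,Vol,KV}. Those works obtain the limit as a sum of many contributions, which suits Gaussian and stable laws. To handle an arbitrary $Y$, we separate the scales of consecutive terms by a random cut, so that at any given time only one term matters with high probability.

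Theorem \ref{thm:any} is proved in Section \ref{sec:any}. The appendix collects standard facts on entropy and weak convergence.

\subsubsection{Notations}
We write $\log$ for the logarithm in base $2$, $[x]$ for the integer part, $\Rightarrow^d$ for convergence in distribution, and $\T=\R/\Z$. The relation $x\lesssim y$ means $x\leq Cy$ with $C$ independent of the running indices. Constants $C,C_r$ may change from line to line. For a path, $\|\cdot\|_\infty$ is the supremum over $[0,1]$. For a path $x$ on $[0,\infty)$, $x^{(\eps)}$ is its polygonal interpolation with nodes at the multiples of $\eps$.

\section{The system}\label{sec:system}

\subsection{A time change of a product flow}
Let $N=\Gamma\backslash \mathrm{PSL}_2(\R)$ be the unit tangent bundle of a closed connected oriented hyperbolic surface and $\lambda$ its Haar probability measure. Let $g_t$ and $h_s$ be the geodesic and horocycle flows, with generators $G$ and $U$, normalised so that
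\begin{equation}\label{eq:comm}
g_th_s=h_{2^{-t}s}g_t .
\end{equation}
Both are analytic and preserve $\lambda$. The horocycle flow is mixing, and it has zero topological entropy since its derivative grows polynomially.

Put $\omega=(1,\sqrt2)$, and for $w\in\T^2\setminus\{0\}$ let
\[
\rho(w)=\left(\sin^2\pi w_1+\sin^2\pi w_2\right)^{1/5},\qquad u=\frac1\rho,\qquad J=c_0\rho^4,
\]
where $c_0=\int\rho^{-4}dw<\infty$. Let $X=J\,\omega\cdot\nabla_w$, and let $\mu=J^{-1}dw$, a probability measure. On $M^\circ=(\T^2\setminus\{0\})\times N$ define
\[
Z=X+JU,\qquad m=\mu\times\lambda .
\]
Thus $Z$ is a time change of the product of a linear flow and the horocycle flow, and it is divergence free with respect to $m$.

\subsection{Gluing in the missing fibre}\label{sub:glue}
On the neighbourhood $\{\rho<1\}$ of $0\in\T^2$ take $w_1,w_2\in(-\frac12,\frac12)$, and introduce a coordinate $z$ in the open unit disc by
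\begin{equation}\label{eq:chart}
\sin\pi w_1=|z|^4z_1,\qquad \sin\pi w_2=|z|^4z_2 .
\end{equation}
The map $z\mapsto w$ is an analytic homeomorphism and a local diffeomorphism away from $0$. Note that $\rho=|z|^2$. Let $B$ be the analytic surface obtained from $\T^2$ by using $z$ as the chart at $0$. It is homeomorphic, hence diffeomorphic, to $\T^2$. The identity map from $B$ to $\T^2$ is analytic.

Let $M$ be the union of $M^\circ$ and $\{|z|<1\}\times N$, in which $(w,y)$ is identified with $(z,y')$ when $z\neq0$, \eqref{eq:chart} holds and
\[
y'=g_{u(w)}h_{-w_1}y .
\]
This is an analytic fibre bundle over $B$ with fibre $N$, hence a closed analytic manifold. By \eqref{eq:comm}, the point $\hat y=g_{u(w)}y$ equals $h_{2^{-u}w_1}y'$, and $2^{-u}=2^{-1/|z|^2}$ is $C^\infty$ at $z=0$. Therefore $(w,\hat y)$ is a $C^\infty$ diffeomorphism from $M$ to $B\times N$. We use it to measure $C^r$ norms on $M$.

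\begin{proposition}\label{prop:system}
The measure $m$ extends to an analytic volume on $M$, and $Z$ extends to an analytic vector field which vanishes on $M\setminus M^\circ$. Its flow $\varphi_t$ preserves $m$, is mixing and has zero topological entropy.
\end{proposition}

\begin{proof}
The Jacobian of $z\mapsto|z|^4z$ is $5|z|^8=5\rho^4$, so by \eqref{eq:chart}
\begin{equation}\label{eq:mu}
\mu=\frac{5\,dz_1\wedge dz_2}{c_0\pi^2\cos\pi w_1\cos\pi w_2}.
\end{equation}
This is an analytic area form on the disc. The maps $y\mapsto y'$ preserve $\lambda$, so $m$ extends as claimed. The form $\iota_X\mu=dw_2-\sqrt2\,dw_1$ is analytic in $z$ and vanishes at $z=0$, so the same holds for $X$. The point $h_{-w_1}y$ is constant along $Z$. Hence $Z=X+(Xu)G$ in the coordinates $(z,y')$. Direct differentiation gives
\[
Xu=-\frac{2\pi c_0}{5}\left(z_1\cos\pi w_1+\sqrt2\,z_2\cos\pi w_2\right),
\]
which is analytic and vanishes at $z=0$. This proves the first sentence, and $m$ is invariant because $Z$ is divergence free.

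The set $M\setminus M^\circ$ consists of fixed points. On $M^\circ$,
\begin{equation}\label{eq:flow}
\varphi_t(w,y)=\left(w+s(t,w)\omega,\ h_{s(t,w)}y\right),
\end{equation}
where $s(t,w)$ is the integral of $J$ along the $X$-orbit of $w$ up to time $t$. By Fact \ref{fact:entropy} every invariant probability measure has zero entropy, and the variational principle gives zero topological entropy.

The flow of $X$ is the special flow over the rotation by $\sqrt2$ under the roof
\[
\mathsf r(x)=\int_{-1/2}^{1/2}\frac{ds}{J(s,x+\sqrt2s)},
\]
which is smooth on $\T\setminus\{0\}$ and bounded away from zero. Near $w=0$ the derivatives of order $k$ of $J^{-1}-c_0^{-1}(\pi|w|)^{-8/5}$ are $O(|w|^{2/5-k})$. The substitution $s=|x|s'$ then shows that for some $C>0$,
\[
\mathsf r^{(k)}(x)\sim\frac{d^k}{dx^k}\,C|x|^{-3/5}\quad\text{as }x\to0^{\pm},\qquad k=0,1,2 .
\]
Kochergin \cite{Koc} proved that the special flow over any irrational rotation, under a roof with such a power singularity of exponent in $(0,1)$, is mixing. In particular, by the ergodic theorem,
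\begin{equation}\label{eq:lln}
\lim_{t\to\infty}\frac{s(t,w)}t=\int J\,d\mu=1\quad\text{for $\mu$-almost every }w .
\end{equation}
It suffices to test mixing of $\varphi_t$ on bounded functions of the form $f_1(w)f_2(y)$. If $f_2$ is constant, use mixing of the base. If $\int f_2\,d\lambda=0$, use \eqref{eq:flow}, \eqref{eq:lln}, mixing of $h_s$ and dominated convergence.
\end{proof}

From now on $T=\varphi_1$.

\subsection{Making slow variables smooth}
Fix a smooth function $\chi\geq0$, not identically zero, with support in $(0,1)$. For an integer $a\geq2$ set
\[
\chi_a(w)=\frac{\chi(u(w)-a)}{\int\chi(u-a)\,dw}.
\]
By \eqref{eq:mu} and polar coordinates, the denominator is at least a constant times $a^{-6}$. On $\{a\leq u\leq a+1\}$ each derivative of $u$, with respect to $w$ or to $z$, is bounded by a constant times a power of $a$. Hence $\|\chi_a\|_{C^r(\T^2)}\leq C_ra^{C_r}$.

Since $|k\cdot\omega|\gtrsim1/|k|$ for $k\in\Z^2\setminus\{0\}$, Fourier series give a smooth function $\xi_a$ with
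\begin{equation}\label{eq:xi}
\omega\cdot\nabla\xi_a=\chi_a-1,\qquad \|\xi_a\|_{C^r(\T^2)}\leq C_r\|\chi_a\|_{C^{r+4}(\T^2)}\leq C_ra^{C_r}.
\end{equation}
For $\Psi\in C^\infty(N,\R^d)$ define a function on $M^\circ$ by
\[
\Psi^{[a]}(w,y)=\Psi\left(g_ah_{\xi_a(w)}y\right).
\]

\begin{lemma}\label{lem:smooth}
The function $Z\Psi^{[a]}$ is supported in $\{a\leq u\leq a+1\}$, and for every $r$,
\[
\left\|Z\Psi^{[a]}\right\|_{C^r(M)}\leq C_ra^{C_r}2^{-a}\|\Psi\|_{C^{r+1}(N)} .
\]
\end{lemma}

\begin{proof}
Along $Z$, the point $h_{\xi_a(w)}y$ moves on its horocycle with speed $J(1+\omega\cdot\nabla\xi_a)=J\chi_a$. By \eqref{eq:comm} and $y=g_{-u}\hat y$,
\[
Z\Psi^{[a]}=2^{-a}J(w)\chi_a(w)\,(U\Psi)\left(h_{2^{-a}\xi_a(w)}\,g_{a-u(w)}\,\hat y\right).
\]
On the support of $\chi_a$ both $a-u$ and $2^{-a}\xi_a$ are bounded uniformly in $a$. The map $(s,t,\hat y)\mapsto h_sg_t\hat y$ is thus evaluated on a fixed compact set. Since $w$ is a smooth function on $B$, the bounds for $\chi_a$ and $\xi_a$ also hold in $C^r(B)$. The chain rule finishes the proof.
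\end{proof}

\section{Target arrays and the function}\label{sec:function}

In this section and the next, $H>0$ is arbitrary, $Y$ is an $\R^d$-valued $H$-sssi process and $b$ is a positive regularly varying function of index $H$.

\subsection{Target arrays}
For integers $0\leq k\leq k'$ and $q\geq0$ let
\[
q_{k,k'}=2^k\left[q2^{-k}\right]-2^{k'}\big[q2^{-k'}\big]\in\big[0,2^{k'}\big).
\]
Given also an integer $\ell\geq2$, set
\[
V^{\ell}_{k,k'}(q)=Y(q_{k,k'})\,1_{\left[|Y(q_{k,k'})|\leq\ell2^{Hk'}\right]}.
\]
In words, $Y$ is sampled at the multiples of $2^k$, truncated, and repeated with period $2^{k'}$. This array looks like $Y$ on time scales between $2^k$ and $2^{k'}$. It is constant on most shorter intervals, and it is negligible on much longer ones.

\subsection{Embedding the arrays in the horocycle flow}

\begin{lemma}\label{lem:tower}
For all $L,\eps>0$ there is a surface $\Sigma\subset N$, a finite disjoint union of embedded open squares, such that $(p,t)\mapsto h_tp$ is a diffeomorphism from $\Sigma\times(0,L)$ onto an open set of measure greater than $1-\eps$.
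\end{lemma}

\begin{proof}
Cover $N$ by finitely many charts in which $U$ is the third coordinate field. By regularity of $\lambda$, their domains contain pairwise disjoint open sets of total measure greater than $1-\eps/2$. For small $L_0$, the open cubes of the coordinate grids of mesh $L_0$ whose closures lie in these sets have total measure greater than $1-\eps$. Their bottom faces form a surface as required, for the height $L_0$. Its image under $g_{\log(L_0/L)}$ works for the height $L$, by \eqref{eq:comm}.
\end{proof}

We call this open set a \textbf{tower}. Since $\lambda$ is invariant under $h_s$, its normalised restriction to the tower is the product of a smooth probability measure $\nu$ on $\Sigma$ and the uniform measure on $(0,L)$. For the same reason, every interval $I\subset\R$ satisfies
\begin{equation}\label{eq:flux}
\lambda\Big(\bigcup_{t\in I}h_t\Sigma\Big)\leq\frac{|I|}L .
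\end{equation}

Fix a non-constant analytic function $\gamma:N\to[0,1]$. Its distribution under $\lambda$ has no atoms. A \textbf{type} is a triple of integers $(\ell,\ell',\ell'')$ with $2\leq\ell\leq\ell'\leq\ell''\leq\ell+1$. For each type fix a tower of height $L=2^{3\ell+\ell'}$ and measure greater than $1-1/\ell$. On its base define
\[
\kappa(p)=\ell\,\gamma(g_{3\ell+3\ell'}p),\qquad \kappa'(p)=3\ell+\ell'\gamma(g_{3\ell+3\ell'+3\ell''}p),
\]
and put $k=[\kappa]$, $k'=[\kappa']$. Then $0\leq k\leq\ell$ and $3\ell\leq k'\leq\log L$.

\begin{lemma}\label{lem:copy}
There are Borel maps $v_q:\Sigma\to\R^d$ and smooth compactly supported maps $\tilde v_q:\Sigma\to\R^d$, $0\leq q<L$, such that:
\begin{itemize}
\item[(a)] Under $\nu$, the conditional law of $(v_q)_{q<L}$ given $(k,k')$ is the law of $\big(V^\ell_{k,k'}(q)\big)_{q<L}$.
\item[(b)] $|\tilde v_q|\leq\ell2^{H\kappa'}$ everywhere.
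\item[(c)] $\nu\left(\max_q|\tilde v_q-v_q|>L^{-H}\right)<1/\ell$.
\end{itemize}
\end{lemma}

\begin{proof}
The pair $(k,k')$ takes finitely many values. Each level set of positive measure is a non-atomic standard measure space, so it carries a random vector with any prescribed law. This gives (a). The maps $v_q/(\ell2^{H\kappa'})$ take values in the unit ball almost everywhere. Approximate them in measure by smooth compactly supported maps into the unit ball, and multiply by the smooth bounded function $\ell2^{H\kappa'}$.
\end{proof}

Fix these maps once for each type. Let $\beta:\R\to[0,1]$ be smooth and non-decreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $0<\delta\leq\frac12$, the \textbf{block} of the given type and width $\delta$ is the function $\Psi\in C^\infty(N,\R^d)$ which vanishes off the tower and is given on it by
\begin{equation}\label{eq:block}
\Psi(h_tp)=\sum_{q=1}^{L-2}\tilde v_q(p)\left(\beta\Big(\frac{t-q}\delta\Big)-\beta\Big(\frac{t-q-1}\delta\Big)\right).
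\end{equation}
Let $P(p,t)$ be the same sum with $v_q$ in place of $\tilde v_q$. For $2\leq q\leq L-2$ and $t\in[q,q+1]$,
\begin{equation}\label{eq:P}
P(p,t)=v_{q-1}(p)+\beta\Big(\frac{t-q}\delta\Big)\big(v_q(p)-v_{q-1}(p)\big).
\end{equation}

\begin{lemma}\label{lem:block} $ $
\begin{itemize}
\item[(a)] $|\Psi(h_tp)|\leq\ell2^{H\kappa'(p)}\leq\ell L^H$ on the tower.
\item[(b)] For $p$ outside a set of $\nu$-measure less than $1/\ell$, we have $|\Psi(h_tp)-P(p,t)|\leq L^{-H}$ for all $t\in(0,L)$.
\item[(c)] For every interval $I$, the set of $y$ such that $s\mapsto\Psi(h_sy)$ is not constant on $I$ has measure at most $\delta+|I|$.
\item[(d)] $\|\Psi\|_{C^r}\leq C(\ell,r)\delta^{-r}$, where $C(\ell,r)$ is non-decreasing in $r$ and does not depend on $\ell',\ell'',\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
The weights in \eqref{eq:block} are non-negative with sum at most one, which gives (a) and (b). A point as in (c) lies in $h_t\Sigma$ for some $t\in[q,q+\delta]-I$ with $1\leq q<L$, so (c) follows from \eqref{eq:flux}. Part (d) holds because the $\tilde v_q$ do not depend on $\delta$, and only finitely many types begin with $\ell$.
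\end{proof}

\subsection{Definition of the function}
Fix a positive function $\eta$ with $\eta(x)\to0$ as $x\to\infty$. It is needed only for Theorem \ref{thm:any}. Choose non-decreasing integers $2\leq\ell_i\to\infty$, with $\ell_{i+2}\leq\ell_i+1$, such that for all large $i$ and all $x\geq2^i$,
\begin{gather}
C(\ell_i,\ell_i)\leq i,\qquad \eta(x)\leq2^{-7\ell_i},\label{eq:slow}\\
\left|\frac{b(tx)}{t^Hb(x)}-1\right|\leq\frac1{\ell_i}\quad\text{whenever }|\log t|\leq6\ell_i .\label{eq:reg}
\end{gather}
With a fixed $\ell$ in place of $\ell_i$ these conditions hold for all large $i$, the last one by the uniform convergence theorem \cite[Theorem 1.5.2]{BGT}. It is therefore enough to let $\ell_i$ increase sufficiently slowly.

Set $a_1=2$, $a_{i+1}=a_i+3\ell_i$ and $\delta_i=1/(2i^2)$. Let $\Psi_i$ be the block of type $(\ell_i,\ell_{i+1},\ell_{i+2})$ and width $\delta_i$. The objects attached to it are denoted by $L_i,\kappa_i,\kappa_i',k_i,k_i',P_i$. Define
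\[
F=\sum_{i=1}^\infty b(2^{a_i})\,Z\Psi_i^{[a_i]},\qquad f=\int_0^1F\circ\varphi_t\,dt .
\]
The sum is locally finite on $M^\circ$, so $F$ and $f$ are smooth there.

\begin{lemma}\label{lem:Cinfty}
If $b$ is admissible, then $F$ and $f$ are $C^\infty$ on $M$.
\end{lemma}

\begin{proof}
Fix $r$ and take $i$ so large that $\ell_i\geq r+1$. By Lemma \ref{lem:block}.(d) and \eqref{eq:slow}, $\|\Psi_i\|_{C^{r+1}}\leq i(2i^2)^{r+1}$. Since $i\leq a_i$, Lemma \ref{lem:smooth} bounds the $C^r(M)$ norm of the $i$-th term of $F$ by $C_ra_i^{C_r}2^{-a_i}b(2^{a_i})$. This is summable by \eqref{eq:adm}.
\end{proof}

From here on $n$ is a real parameter tending to infinity, and
\[
A_n(t)=\frac1{b(n)}\int_0^{nt}F\circ\varphi_{t'}\,dt' .
\]

\begin{theoremb}
Under $m$, the finite dimensional distributions of $A_n$ on $[0,1]$ converge to those of $Y$. If $Y$ has c\`adl\`ag paths, then $A_n\Rightarrow^dY$ in $(\D[0,1],M_1)$. In addition, for every $t\in(0,1)$,
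\begin{equation}\label{eq:osc}
\sup_{|t'-t|\leq\eta(n)}|A_n(t')-A_n(t)|\to0\quad\text{in probability.}
\end{equation}
\end{theoremb}

Since $A_n(Kt)=\frac{b(Kn)}{b(n)}A_{Kn}(t)$, the first two assertions extend to every interval $[0,K]$. If $b$ is admissible, then $|W_n(t)-A_n(t)|\leq\sup|F|/b(n)\to0$. Theorem \ref{thm:main} therefore follows from Proposition \ref{prop:system}, Lemma \ref{lem:Cinfty} and Theorem 1.b. Without admissibility we still get $S_n(f)/b(n)=A_n(1)\Rightarrow^dY(1)$, which is the claim about $\alpha\leq1$ made in the introduction.

\section{Proof of Theorem 1.b}\label{sec:proof}

Fix $w$ for which \eqref{eq:lln} holds, and write $s(t)=s(t,w)$. Since $m=\mu\times\lambda$, it suffices by dominated convergence to prove the theorem for this $w$, with $y$ distributed according to $\lambda$. Put $y_j=g_{a_j}h_{\xi_{a_j}(w)}y$, which again has law $\lambda$, and
\begin{align*}
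\sigma_j(t)&=2^{-a_j}\int_0^{s(nt)}\chi_{a_j}(w+s'\omega)\,ds'\\
&=2^{-a_j}\left(s(nt)+\xi_{a_j}(w+s(nt)\omega)-\xi_{a_j}(w)\right).
\end{align*}
The function $\sigma_j$ is continuous and non-decreasing, vanishes at $0$, and does not depend on $y$. By \eqref{eq:flow} and \eqref{eq:comm}, $A_n=\sum_jA_{n,j}$, where
\[
A_{n,j}(t)=\frac{b(2^{a_j})}{b(n)}\left(\Psi_j(h_{\sigma_j(t)}y_j)-\Psi_j(y_j)\right).
\]
For large $n$ define $i=i(n)$ by
\begin{equation}\label{eq:i}
a_i+2\ell_i\leq\log n<a_{i+1}+2\ell_{i+1},
\end{equation}
and write $\ell=\ell_i$. We split $A_n$ into
\[
A_n^{(\mathbf S)}=\sum_{j<i}A_{n,j},\qquad A_n^{(\mathbf M)}=A_{n,i}+A_{n,i+1},\qquad A_n^{(\mathbf L)}=\sum_{j\geq i+2}A_{n,j}.
\]
The first two assertions of Theorem 1.b follow from Slutsky's theorem and the next proposition. The third is proved at the end of the section.

\begin{proposition}\label{prop:SML} $ $
\begin{itemize}
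\item[(a)] $\|A_n^{(\mathbf S)}\|_\infty\to0$ uniformly in $y$.
\item[(b)] The finite dimensional distributions of $A_n^{(\mathbf M)}$ on $[0,1]$ converge to those of $Y$. If $Y$ has c\`adl\`ag paths, then $A_n^{(\mathbf M)}\Rightarrow^dY$ in $(\D[0,1],M_1)$.
\item[(c)] $\lambda\big(\|A_n^{(\mathbf L)}\|_\infty\neq0\big)\to0$.
\end{itemize}
\end{proposition}

Parts (c) and (a) are short, so we start with them.

\begin{proof}[Proof of Proposition \ref{prop:SML}.(c)]
For large $n$ we have $s(n)\leq2n$. By Lemma \ref{lem:block}.(c) and \eqref{eq:xi}, the probability in question is at most
\[
\sum_{j\geq i+2}\big(\delta_j+\sigma_j(1)\big)\leq4n2^{-a_{i+2}}+\sum_{j\geq i+2}\left(\delta_j+Ca_j^C2^{-a_j}\right).
\]
By \eqref{eq:i} the first term is at most $2^{2-\ell}$. The second is the tail of a convergent series.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:SML}.(a)]
The integers $\bar a_j=a_{j+1}+\ell_{j+1}$ are strictly increasing and satisfy $2^{a_j}L_j=2^{\bar a_j}$. By Lemma \ref{lem:block}.(a) and \eqref{eq:reg},
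\[
\|A_{n,j}\|_\infty\lesssim\frac{\ell_j\,b(2^{\bar a_j})}{b(n)} .
\]
Since $b(2^{a+1})/b(2^a)\to2^H>1$, we have $\sum_{1\leq a'\leq a}b(2^{a'})\lesssim b(2^a)$. Using \eqref{eq:reg} and \eqref{eq:i} we conclude that
\[
\|A_n^{(\mathbf S)}\|_\infty\lesssim\frac{\ell\,b(2^{a_i+\ell})}{b(n)}\lesssim\ell\left(\frac{2^{a_i+\ell}}n\right)^H\leq\ell2^{-H\ell}\to0 .\qedhere
\]
\end{proof}

\subsection{Proving Proposition \ref{prop:SML}.(b)}
In this subsection $j\in\{i,i+1\}$, $n_j=n2^{-a_j}$ and $R=\sqrt\ell$. By \eqref{eq:i},
\begin{equation}\label{eq:nj}
2\ell\leq\log n_i\leq6\ell,\qquad-\ell\leq\log n_{i+1}\leq2\ell_{i+1}.
\end{equation}
As $a_j\leq2\log n$, we have $\sup|\xi_{a_j}|=o(n)$. Together with \eqref{eq:reg} and \eqref{eq:lln} this gives
\begin{equation}\label{eq:scale}
\frac{b(2^{a_j})}{b(n)}=(1+o(1))\,n_j^{-H},\qquad\sup_{0\leq t\leq1}\left|\frac{\sigma_j(t)}{n_j}-t\right|\to0 .
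\end{equation}
In particular $\sigma_j(1)\leq2n_j$ for large $n$.

The scales of the two middle blocks are separated by the \textbf{cut}
\[
\mathsf c(y)=a_{i+1}+\ell_{i+1}\gamma(g_{a_{i+3}}y).
\]

\begin{lemma}\label{lem:cut}
For all large $n$ and all $y$:
\begin{itemize}
\item[(a)] If $0\leq\sigma\leq2n_i$ and $h_\sigma y_i$ lies in the $i$-th tower above the base point $p$, then $|a_i+\kappa_i'(p)-\mathsf c(y)|\leq1$.
\item[(b)] If $y_{i+1}$ lies in the $(i+1)$-th tower above $p$, then $|a_{i+1}+\kappa_{i+1}(p)-\mathsf c(y)|\leq1$.
\end{itemize}
\end{lemma}

\begin{proof}
In both cases $p=h_{\sigma-\tau}y_j$ with $0\leq\sigma\leq2n_j$ and $0<\tau<L_j$. By the definitions of $\kappa$ and $\kappa'$, the number compared with $\mathsf c(y)$ is $a_{i+1}+\ell_{i+1}\gamma(g_{a_{i+3}-a_j}p)$. By \eqref{eq:comm}, $g_{a_{i+3}-a_j}p=h_xg_{a_{i+3}}y$ with
\[
|x|\leq2^{-a_{i+3}}\left(2n+2^{\bar a_j}+\sup|\xi_{a_j}|\right)\leq4\cdot2^{\bar a_{i+1}-a_{i+3}}=4^{1-\ell_{i+2}}.
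\]
The difference is thus at most $\ell_{i+1}4^{1-\ell_{i+2}}\sup|U\gamma|$, which tends to zero.
\end{proof}

When $y_j$ lies in the $j$-th tower, write $y_j=h_{\tau_j}p_j$ and evaluate $k_j,k_j'$ at $p_j$. Conditionally on this event, $\tau_j$ is uniform on $(0,L_j)$ and independent of $p_j$. Let $\A_j$ be the event that $y_j$ lies in the tower and
\[
k_j+R\leq\log n_j\leq k_j'-R .
\]
On $\A_j$ we call the $j$-th block \textbf{active}.

To treat both kinds of convergence at once, let $\varrho$ denote one of the following distances between paths. It is either the maximum of the differences at a fixed finite set of times in $[0,1]$ or, if $Y$ is c\`adl\`ag, the $M_1$ metric. In both cases $\varrho$ is dominated by the uniform distance.

\begin{lemma}\label{lem:one}
With probability tending to one, exactly one of $\A_i,\A_{i+1}$ occurs. Moreover,
\[
\left\|A_n^{(\mathbf M)}-1_{\A_i}A_{n,i}-1_{\A_{i+1}}A_{n,i+1}\right\|_\infty\to0\quad\text{in probability.}
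\]
\end{lemma}

\begin{lemma}\label{lem:active}
For every bounded $\varrho$-Lipschitz functional $\Lambda$ and $j\in\{i,i+1\}$,
\[
\int_{\A_j}\Lambda(A_{n,j})\,d\lambda=\lambda(\A_j)\,\E\Lambda(Y)+o(1).
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:SML}.(b)]
By Lemma \ref{lem:one}, $\lambda(\A_i)+\lambda(\A_{i+1})\to1$ and
\[
\int\Lambda\big(A_n^{(\mathbf M)}\big)d\lambda=\int_{\A_i}\Lambda(A_{n,i})\,d\lambda+\int_{\A_{i+1}}\Lambda(A_{n,i+1})\,d\lambda+o(1).
\]
By Lemma \ref{lem:active} this tends to $\E\Lambda(Y)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:one}]
Let $E^\pm$ be the event that $y_i$ and $y_{i+1}$ both lie in their towers and $\pm(\mathsf c-\log n)\geq R+2$. The law of $\gamma$ has no atoms and $R/\ell\to0$, so $\lambda(E^+\cup E^-)\to1$.

On $E^-$, Lemma \ref{lem:cut} gives $k_i'\leq\log n_i-R$ and $k_{i+1}\leq\log n_{i+1}-R$. Also $k'_{i+1}\geq3\ell_{i+1}\geq\log n_{i+1}+R$ by \eqref{eq:nj}. So block $i+1$ is active and block $i$ is not. By Lemmas \ref{lem:block}.(a) and \ref{lem:cut}.(a) and \eqref{eq:scale}, on $E^-$ we have
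\[
\|A_{n,i}\|_\infty\lesssim n_i^{-H}\ell\,2^{H(\mathsf c-a_i)}\leq\ell2^{-H\sqrt\ell}\to0 .
\]

On $E^+$, Lemma \ref{lem:cut} gives $k_i'\geq\log n_i+R$ and
\begin{equation}\label{eq:high}
k_{i+1}\geq\log n_{i+1}+R .
\end{equation}
Also $k_i\leq\ell\leq\log n_i-R$ by \eqref{eq:nj}. So block $i$ is active and block $i+1$ is not. It remains to show that $A_{n,i+1}$ is negligible on the event \eqref{eq:high}.

Let $j=i+1$, condition on a point $p_j$ satisfying \eqref{eq:high}, and write $k=k_j$. By Lemma \ref{lem:copy}.(a), almost surely $v_q(p_j)$ depends on $q$ only through $[q2^{-k}]$. By \eqref{eq:P}, $P_j(p_j,\cdot)$ is then constant on each interval
\[
\left[x2^k+\delta_j,(x+1)2^k\right]\cap[2,L_j-1],\qquad x\in\Z .
\]
The probability that $[\tau_j,\tau_j+2n_j]$ is not contained in one of these is at most
\[
\frac{\delta_j+2n_j}{2^k}+\frac{3+2n_j}{L_j}\leq\delta_j+\frac3{L_j}+2^{2-R}\to0 .
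\]
If it is so contained, and $p_j$ is not in the exceptional set of Lemma \ref{lem:block}.(b), then $\|A_{n,j}\|_\infty\lesssim(n_jL_j)^{-H}\leq2^{-3H\ell}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:active}]
Write $k,k',\tau$ for $k_j,k_j',\tau_j$. Call $\tau$ \textbf{good} if the interval
\[
\left[\tau-2^{k+1},\ \tau+2n_j+2^{k+1}\right]
\]
contains no multiple of $2^{k'}$. Since $2^{k'}$ divides $L_j$, the probability that $\A_j$ occurs and $\tau$ is not good is at most $6\cdot2^{-R}$. For good $\tau$ we have $[\tau,\tau+2n_j]\subset[2,L_j-2]$. By Lemma \ref{lem:block}.(b) we may therefore replace $A_{n,j}$ by
\begin{equation}\label{eq:ideal}
t\mapsto\frac{b(2^{a_j})}{b(n)}\big(P_j(p_j,\tau+\sigma_j(t))-P_j(p_j,\tau)\big).
\end{equation}
Indeed, outside an event of probability at most $1/\ell$, the uniform error is $O((n_jL_j)^{-H})=o(1)$.

Now condition on values of $(k,k',\tau)$ for which $\A_j$ holds and $\tau$ is good. It suffices to show that the conditional law of \eqref{eq:ideal} converges to that of $Y$, for every choice of such values along every sequence $n\to\infty$. By Lemma \ref{lem:copy}.(a), we may substitute $V^{\ell_j}_{k,k'}(q)$ for $v_q(p_j)$.

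We first remove the truncation. By \eqref{eq:P}, the value of \eqref{eq:ideal} at one time involves at most four values of $Y$, all at times below $2^{k'}$. By self-similarity each of them is truncated with probability at most $\P(|Y(1)|>\ell)$. If $Y$ is c\`adl\`ag, the probability that any value at all is truncated is at most $\P(\|Y\|_\infty>\ell)$. Both bounds tend to zero, so for either choice of $\varrho$ we may use $Y(q_{k,k'})$ in place of $V^{\ell_j}_{k,k'}(q)$.

Define a continuous non-decreasing function $\varpi$ by
\[
\varpi(t)=2^k\left(x-1+\beta\Big(\frac{t-x2^k}{\delta_j}\Big)\right)\quad\text{for }t\in\left[x2^k,(x+1)2^k\right],\ x\in\Z .
\]
It satisfies $0\leq t-\varpi(t)\leq2^{k+1}$. Let $q_0$ be the largest multiple of $2^{k'}$ below $\tau$. Since $\tau$ is good, \eqref{eq:P} now reads
\[
P_j(p_j,t)=Y^{(2^k)}(\varpi(t)-q_0)\quad\text{for }t\in[\tau,\tau+2n_j].
\]
Let $t_0\geq0$ be the largest multiple of $2^k$ not exceeding $\varpi(\tau)-q_0$, and put
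\[
\eps_n=\frac{2^k}{n_j},\qquad\vartheta_n(t)=\frac{\varpi(\tau+\sigma_j(t))-q_0-t_0}{n_j}.
\]
Then $\eps_n\leq2^{-R}$. The function $\vartheta_n$ is non-negative, continuous and non-decreasing, and $|\vartheta_n(t)-\sigma_j(t)/n_j|\leq3\eps_n$. By \eqref{eq:scale} it tends uniformly to the identity.

The process $t\mapsto n_j^{-H}(Y(t_0+n_jt)-Y(t_0))$ has the law of $Y$. Hence, by \eqref{eq:scale} again, \eqref{eq:ideal} has the law of
\[
(1+o(1))\left(Y^{(\eps_n)}(\vartheta_n(\cdot))-Y^{(\eps_n)}(\vartheta_n(0))\right),
\]
with a deterministic factor $1+o(1)$. This converges to $Y$ by Lemma \ref{lem:interp}.
\end{proof}

\subsection{Proving \eqref{eq:osc}}
By Proposition \ref{prop:SML}.(a) and (c), only $j\in\{i,i+1\}$ need to be considered. The function $s$ is Lipschitz with constant $\sup J$. By \eqref{eq:xi}, \eqref{eq:slow} and \eqref{eq:nj}, $\sigma_j$ therefore maps $[t-\eta(n),t+\eta(n)]$ onto an interval $I$ with
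\[
|I|\lesssim n_j\eta(n)+a_j^C2^{-a_j}\leq2^{-\ell}+a_j^C2^{-a_j}\to0 .
\]
By Lemma \ref{lem:block}.(c), $A_{n,j}$ is constant on $[t-\eta(n),t+\eta(n)]$ with probability tending to one. This completes the proofs of Theorem 1.b and Theorem \ref{thm:main}. \qed

\section{Proof of Theorem \ref{thm:any}}\label{sec:any}

We transport the flow to an open subset of $M'$ of full measure, and make it flat on the complement. This strategy goes back to Katok \cite{Kat} and Brin \cite{Bri}.

Let $D=\dim M'$. Replace $(M,m,\varphi_t)$ by its product with an ergodic linear flow on $\T^{D-5}$, keeping the same notation. The product has zero topological entropy, and it is ergodic because the original flow is mixing. Theorem 1.b still holds, with $F$ lifted to the product. By Subsection \ref{sub:glue}, $M$ is now diffeomorphic to $\T^{D-3}\times N$.

Call a smooth tensor on an open set $O\subset M'$ \textbf{flat} if each of its derivatives is $o(\operatorname{dist}(x,M'\setminus O))$ as $x$ approaches $M'\setminus O$. The extension of a flat tensor by zero is $C^\infty$.

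\begin{proposition}\label{prop:transfer}
There are a closed submanifold $\mathcal K\subset M$ of codimension two, an open set $O\subset M'$ of full measure, and a diffeomorphism $\psi:O\to M\setminus\mathcal K$ such that $\psi^*\theta$ is flat for every smooth form $\theta$ on $M$ of degree $D-1$ or $D$.
\end{proposition}

\begin{proof}
\emph{Cutting $M$ open.} By the Lickorish--Wallace theorem \cite{Lic,Wal}, every closed connected orientable $3$-manifold is obtained from $S^3$ by surgery on a link. Hence $N$ contains a link whose exterior $E$ embeds in $\R^3$. Polar coordinates around the link give a smooth map $E\to N$ which sends $\partial E$ onto the link, and sends the interior of $E$ diffeomorphically onto its complement.

Let $Q=\T^{D-3}\times E$, with interior $Q^\circ$, and let $\mathcal K$ be the product of $\T^{D-3}$ and the link. We obtain a smooth map $\Pi:Q\to M$ with $\Pi(\partial Q)=\mathcal K$, which restricts to a diffeomorphism $Q^\circ\to M\setminus\mathcal K$. Since $\T^{D-3}\times\R$ embeds in $\R^{D-2}$, the manifold $Q$ embeds in $\R^D$. So there is an embedding $e_1:Q\to M'$.

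\emph{Filling $M'$.} Fix a collar $\partial Q\times[0,1]$, with coordinate $x$ vanishing on $\partial Q$. Let $Q_k=Q\setminus\{x<2^{-k}\}$, and call $\{2^{-k-1}\leq x\leq2^{-k}\}$ the $k$-th shell. Given an embedding $e_k:Q\to M'$, put $O_k=M'\setminus e_k(Q_k)$. Since $M'$ is connected, every component of $O_k$ meets the image of the interior of the $k$-th shell.

Choose finitely many disjoint closed coordinate balls in $O_k$ which cover at least half of its measure. By shrinking these balls and then moving their centres, we find a diffeomorphism $\Delta$ of $M'$, compactly supported in $O_k$, which carries them into the image of the $k$-th shell. The embedding $e_{k+1}=\Delta^{-1}e_k$ agrees with $e_k$ on $Q_k$, and $m'(O_{k+1})\leq\frac12m'(O_k)$. The limit $e$ is thus a diffeomorphism from $Q^\circ$ onto an open set $O$ of full measure.

\emph{Flattening.} Choose $C_k\geq1$ such that transport by $e$ multiplies the $C^r$ norms of forms on the $k$-th shell by at most $C_k$, for all $r\leq k$. Let
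\[
\eps_k=\frac{\min\{1,\operatorname{dist}(e(Q_{k+1}),M'\setminus O)\}}{kC_k}.
\]
Take a diffeomorphism $\zeta$ of $(0,1]$, equal to the identity near $1$, such that for every $k\geq2$ the function $\zeta$ and its first $k+1$ derivatives are bounded by $\eps_k$ on $[2^{-k-1},2^{-k}]$. It is obtained by integrating a locally finite sum of bump functions whose positive coefficients decrease fast enough towards $0$. Regard $\zeta$ as a diffeomorphism of $Q^\circ$ acting on the collar coordinate, and set $\psi=\Pi\circ\zeta\circ e^{-1}$.

Since $\dim\mathcal K=D-2$, the pull-back of $\Pi^*\theta$ to $\partial Q$ vanishes. On the collar we can therefore write $\Pi^*\theta=x\theta_1+dx\wedge\theta_2$, with smooth forms $\theta_1,\theta_2$. Then
\[
\zeta^*\Pi^*\theta=\zeta(x)\,\zeta^*\theta_1+\zeta'(x)\,dx\wedge\zeta^*\theta_2 .
\]
For $k\geq\max\{r,2\}$, the $C^r$ norm of this form on the $k$-th shell is at most $\eps_k$ times a constant depending only on $\theta$ and $r$. By the choice of $\eps_k$, the form $\psi^*\theta$ is flat.
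\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:any}]
Orient $O$ by means of $\psi$. Define $J'>0$ on $O$ by $\psi^*m=J'm'$, and put $Z'=J'\psi^*Z$. For a smooth function $F$ on $M$ put $F'=J'\cdot F\circ\psi$. Then
\[
\iota_{Z'}m'=\psi^*(\iota_Zm),\qquad F'm'=\psi^*(Fm).
\]
By Proposition \ref{prop:transfer}, $J'$, $Z'$ and $F'$ are flat, and we extend them by zero. The form $\iota_Zm$ is closed, so the flow $\varphi_t'$ of $Z'$ preserves $m'$. It fixes every point outside $O$, and on $O$ it satisfies
\[
\psi(\varphi_t'x)=\varphi_{s'(t,x)}(\psi x),\qquad s'(t,x)=\int_0^tJ'(\varphi'_{t'}x)\,dt' .
\]
By Fact \ref{fact:entropy} and the variational principle, it has zero topological entropy. Since $\mathcal K$ has codimension two, almost every orbit of $\varphi_t$ misses it, and such an orbit is the image of a single orbit of $\varphi'_t$. Hence $\varphi_t'$ is ergodic.

As $\int J'dm'=1$, the ergodic theorem shows that $\vartheta_n(t)=s'(nt,x)/n$ tends to the identity uniformly on $[0,1]$, almost surely. Choose $\eta(n)\to0$ with $m'(\|\vartheta_n-\mathrm{id}\|_\infty>\eta(n))\to0$. None of these choices depends on $Y$ or $b$.

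Given $Y$ and an admissible $b$, let $F$ be the function of Section \ref{sec:function} for this $\eta$. Then
\[
A_n'(t):=\frac1{b(n)}\int_0^{nt}F'\circ\varphi_{t'}'\,dt'=(A_n\circ\psi)(\vartheta_n(t)).
\]
The measure $\psi_*m'$ is absolutely continuous with respect to $m$. All but countably many time-$\tau$ maps of an ergodic flow are ergodic, and $|A_n\circ\varphi_\tau-A_n|\leq2\tau\sup|F|/b(n)$ at all times. By Fact \ref{fact:eagleson}, the distributional convergence in Theorem 1.b therefore holds under $\psi_*m'$ as well. So does \eqref{eq:osc}, by absolute continuity.

By \eqref{eq:osc}, $A_n'(t)-(A_n\circ\psi)(t)\to0$ in probability for each $t\in(0,1)$. This gives convergence of the finite dimensional distributions of $A'_n$ on $(0,1)$, and by rescaling $n$, at all times. If $Y$ is c\`adl\`ag, then $(A_n\circ\psi,\vartheta_n)\Rightarrow^d(Y,\mathrm{id})$ in $(\D[0,2],M_1)\times C[0,1]$. The Skorohod representation theorem and Lemma \ref{lem:time} give $A'_n\Rightarrow^dY$ in $(\D[0,1],M_1)$.

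Finally, fix $\tau>0$ such that $T'=\varphi'_\tau$ is ergodic, and let $f'=\tau^{-H}\int_0^\tau F'\circ\varphi_t'\,dt$. Up to an error which tends uniformly to zero,
\[
\frac{S_{[nt]}(f')}{b(n)}=\frac{b(n\tau)}{\tau^Hb(n)}A'_{n\tau}(t).
\]
The ratio on the right tends to one, so $T'$ is universal.
\end{proof}

\section{Appendix: Entropy and weak convergence under time changes}

\begin{fact}\label{fact:entropy}
Let $\Phi_t$ be a continuous flow of zero topological entropy on a compact metric space, and $J$ a positive bounded continuous function on an open subset $O$. Suppose that $\Phi'_t$ is a continuous flow on $O$ with $\Phi_t'x=\Phi_{s(t,x)}x$, where $s(t,x)=\int_0^tJ(\Phi'_{t'}x)\,dt'$. Then every $\Phi'$-invariant probability measure $\mu'$ on $O$ has zero entropy.
\end{fact}

Indeed, by recurrence $s(t,x)\to\pm\infty$ as $t\to\pm\infty$ for $\mu'$-almost every $x$. The normalisation $\bar\mu$ of $J\mu'$ is then $\Phi$-invariant, and the formula of Abramov and Totoki \cite{Abr,Tot} gives $h_{\mu'}(\Phi_1')=h_{\bar\mu}(\Phi_1)\int J\,d\mu'=0$.

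The next statement is Eagleson's theorem, in the form given by Zweim\"uller \cite{Zwe}.

\begin{fact}\label{fact:eagleson}
Let $T$ be ergodic for the probability measure $m$. Let $R_n$ be measurable maps into a separable metric space such that the distance between $R_n\circ T$ and $R_n$ tends to zero in probability. If $R_n$ converges in distribution under $m$, then it converges to the same limit under every probability measure which is absolutely continuous with respect to $m$.
\end{fact}

We use the strong $M_1$ metric. It is the infimum of the uniform distances between monotone parametrisations of the two graphs, completed by line segments at the jumps. The following properties can be found in \cite[Chapter 12]{Whi}.
\begin{itemize}
\item The metric is dominated by the uniform distance.
\item Convergence in $M_1$ is locally uniform at continuity points of the limit, and it passes to the restrictions to $[0,K]$ when $K$ is such a point.
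\item If $x$ is c\`adl\`ag and continuous at $K$, then $x^{(\eps)}\to x$ in $(\D[0,K],M_1)$ as $\eps\to0$.
\end{itemize}

\begin{lemma}\label{lem:time}
Let $x_n$ be continuous paths with $x_n\to x$ in $(\D[0,2],M_1)$, where $x$ is continuous at $1$. Let $\vartheta_n:[0,1]\to[0,2]$ be continuous non-decreasing functions which tend uniformly to the identity. Then $x_n\circ\vartheta_n\to x$ in $(\D[0,1],M_1)$.
\end{lemma}

\begin{proof}
Choose $\eps_n\to0$ with $\eps_n>\|\vartheta_n-\mathrm{id}\|_\infty$. Let $\tilde\vartheta_n$ agree with $\vartheta_n$ on $[2\eps_n,1-2\eps_n]$, fix $0$ and $1$, and be affine on the two remaining intervals. Local uniform convergence at $0$ and $1$ gives $\|x_n\circ\vartheta_n-x_n\circ\tilde\vartheta_n\|_\infty\to0$. The pairs $(\mathrm{id},x_n\circ\tilde\vartheta_n)$ and $(\tilde\vartheta_n,x_n\circ\tilde\vartheta_n)$ parametrise the graphs of $x_n\circ\tilde\vartheta_n$ and $x_n|_{[0,1]}$. These two paths are therefore within $M_1$ distance $\eps_n$, and the second converges to $x|_{[0,1]}$.
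\end{proof}

\begin{lemma}\label{lem:interp}
Let $Y$ be $H$-sssi, let $\eps_n\to0$, and let $\vartheta_n$ be as in Lemma \ref{lem:time}. Put
\[
Y_n=Y^{(\eps_n)}\circ\vartheta_n-Y^{(\eps_n)}(\vartheta_n(0)).
\]
Then $Y_n(t)\to Y(t)$ in probability for every $t\in[0,1]$. If $Y$ has c\`adl\`ag paths, then almost surely $Y_n\to Y$ in $(\D[0,1],M_1)$.
\end{lemma}

\begin{proof}
We have $Y(0)=0$, and $|Y(t)-Y(s)|$ has the law of $|t-s|^H|Y(1)|$. So $Y$ is continuous in probability. The first claim follows, since $Y^{(\eps_n)}(\vartheta_n(t))$ is a convex combination of values of $Y$ at two deterministic times tending to $t$. If $Y$ is c\`adl\`ag, then it is almost surely continuous at $0$, $1$ and $2$. The second claim follows from Lemma \ref{lem:time} with $x_n=Y^{(\eps_n)}$.
\end{proof}

\end{document}
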